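\documentclass[10pt,a4paper]{article}
\usepackage[a4paper,left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage{hyperref}

\def\ud{\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\dW}{\mathbf d}
\newcommand{\oW}{\overline W}
\newcommand{\jb}[1]{\langle #1\rangle}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}[defn]{Remark}
\newtheorem{assumptions}[defn]{Assumptions}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
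\allowdisplaybreaks

\title{On the Restoration of Uniqueness in Mean Field Games\\
by a Single Brownian Common Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that one scalar Brownian common noise of arbitrarily small intensity, acting on the players through a suitable nonlinear vector field, makes all second-order mean field games on the torus with controlled drift and smooth data well posed. The vector field is the same for all games. There is no monotonicity assumption and no restriction on the horizon or the dimension. The equilibrium is unique among weak equilibria, is adapted to the common noise, and is generated by a Lipschitz master field. For a given game, finitely many time-independent Fourier modes have the same effect, and the non-anticipative equilibrium is then a continuous function of the Brownian rough path.
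\end{abstract}

\smallskip
\noindent\textbf{Keywords.} Mean field games, Common noise, Regularization by noise, Rough paths

\smallskip
\noindent\textbf{MSC (2020).} 91A16, 60H50, 60H15, 93E20.

\tableofcontents

\section{Introduction}

A mean field game describes a large population of players, each of whom solves a stochastic control problem that depends on the distribution of the others \cite{LL07,HMC06}. If all players are exposed to a common noise, this distribution is random. Compactness arguments then produce weak equilibria, which may contain more randomness than the noise itself \cite{CDL16,CD18}. Uniqueness, and with it adaptedness to the noise, is known on short horizons and under monotonicity conditions \cite{CDLL19,GMMZ22}. Games that reward coordination lie outside this theory and may have a continuum of equilibria.

Rough path methods have recently been brought to the subject, with the aim of representing equilibria as continuous functions of the common noise. They cover McKean--Vlasov dynamics \cite{FHL25}, linear-quadratic games \cite{F26} and existence by compactification \cite{B26}. The underlying control theory consists of the dynamic programming principle of Friz, L\^e and Zhang \cite{FLZ26}, the maximum principle of Horst and Zhang \cite{HZ25} for affine vector fields, and its extension to nonlinear vector fields by Friz, Horst, Theodorakopoulos and Zhang \cite{FHTZ26}. In these control problems the path of the noise is frozen, so that the optimizer may use its future. Recovering the non-anticipative problem requires a penalization, see \cite{BDFF26}. For general non-anticipative games three questions remain. Is the equilibrium unique? Is it a function of the common noise? Is this function continuous?

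Here we show that a suitable noise, however small, makes the answers positive. The reason is the nonlinearity of the vector field. In \cite{FHTZ26} this nonlinearity obstructs the usual convexity argument for sufficiency. For us it is what allows a one-dimensional noise to move the distribution of the players in infinitely many directions.

\subsection{Common noise from a regularization viewpoint}

Nondegenerate forward--backward SDEs are uniquely solvable on every horizon \cite{Del02}. This suggests that a common noise could take the place of monotonicity. The difficulty is that the forward variable of a game is a probability measure, so that a finite-dimensional noise is extremely degenerate.

Uniqueness has been restored when the equilibrium is described by finitely many parameters: by Foguen Tchuendom \cite{FT18} for linear-quadratic games, and by Bayraktar, Cecchin, Cohen and Delarue \cite{BCCD21} for finite state games with Wright--Fisher noise. On continuous state spaces, Delarue \cite{Del19} forced the equilibrium system by an infinite-dimensional Ornstein--Uhlenbeck process. This gives the players labels and introduces a local interaction between them. Delarue and Ouknine \cite{DO24} obtained an intrinsic result in dimension one by means of the rearranged stochastic heat equation, which is again driven by infinitely many Brownian motions. For the forward equation alone, Marx \cite{Mar21} proved weak well-posedness in dimension one, using a noise built from Fourier modes and Girsanov's theorem.

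To our knowledge, no previous result restores uniqueness for general games on a continuous state space by a finite-dimensional noise. When $d\ge2$, we also know of none for a noise, of any dimension, that acts on a player only through its position.

\subsection{Problem formulation and main results}

Let $\cP$ be the space of probability measures on $\T^d=(\R/2\pi\mathbb Z)^d$. Given a random flow $m=(m_t)$ in $\cP$, a representative player controls
\begin{equation}\label{eq:state}
\ud X_t=b(X_t,m_t,a_t)\,\ud t+\sqrt2\,\ud B_t+f_t(X_t)\,\ud W_t,\qquad X_0\sim m_0,
\end{equation}
where $B$ is idiosyncratic and the $\ell$-dimensional Brownian motion $W$ is common to all players. The player minimizes
\begin{equation}\label{eq:cost}
\E\bigg[\int_0^T h(X_t,m_t,a_t)\,\ud t+g(X_T,m_T)\bigg]
\end{equation}
over non-anticipative controls. At an equilibrium, $m_t$ is the conditional law of an optimal $X_t$ given the common information. This information may be larger than that generated by $W$.

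We fix an integer $s\ge d+3$ throughout. The games considered are those of Assumptions~\ref{assu}. They include
\[
b=a\in\R^d,\qquad h=\tfrac12|a|^2+h_0(x,m),
\]
for any horizon $T$ and any $h_0,g$ that are Lipschitz maps from $\cP$, with the $2$-Wasserstein distance, into $C^{s+2}(\T^d)$. We call a game \emph{well posed} if, for every initial law and every common filtration, it has exactly one equilibrium, this equilibrium is adapted to $W$, and the value function is $U(t,x,m_t)$ for a deterministic master field $U$ that is Lipschitz in the measure. Definition~\ref{def:wp} gives the details.

Let $(e_j)_{j\ge1}$ be the real trigonometric orthonormal basis of the Sobolev space $H^s(\T^d;\R^d)$, ordered by frequency. In the following statements, $\epsilon_0>0$ depends only on $d$ and $s$.

\begin{thm}[One Brownian motion]\label{thm:one}
There is a bounded continuous map $f^*:[0,\infty)\to C^{s-d-1}(\T^d;\R^d)$ with the following property. For every $\epsilon\in(0,\epsilon_0]$, every game satisfying Assumptions~\ref{assu} is well posed under the scalar common noise $\epsilon f^*_t(X_t)\,\ud W_t$.
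\end{thm}

The field is a Weierstrass-type series,
\begin{equation}\label{eq:fstar}
f^*_t=\sum_{n\ge1}c_nF_{R_nt},\qquad F_t=\sqrt2\sum_{j\ge1}\cos(2\pi2^jt)\,e_j,
\end{equation}
with rapidly decreasing amplitudes $c_n$ and large frequencies $R_n$. If the noise may depend on bounds for the data, a trigonometric polynomial suffices.

\begin{thm}[Finitely many modes]\label{thm:modes}
Let a game satisfy Assumptions~\ref{assu} and let $\epsilon\in(0,\epsilon_0]$. There is $N_0<\infty$, depending only on $d,s,\epsilon$ and the bounds on the data, such that the game is well posed under each of the common noises
\begin{enumerate}[label=(\alph*)]
\item $\epsilon\sum_{j\le\ell}e_j(X_t)\,\ud W^j_t$, where $N_0\le\ell\le\infty$;
\item $\epsilon\sqrt2\sum_{j\le N}\cos(2\pi2^jRt)\,e_j(X_t)\,\ud W_t$, where $W$ is scalar and $N,R\ge N_0$.
\end{enumerate}
\end{thm}

All these coefficients are $O(\epsilon)$ in $C^{s-d-1}$, uniformly in $\ell,N,R$. Their dependence on the position cannot be dispensed with, see Remark~\ref{rmk:additive}. Our last result answers the third question above. Its precise form is Theorem~\ref{thm:rough}.

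\begin{thm}[Pathwise representation]
In case (a) of Theorem~\ref{thm:modes} with $\ell<\infty$, the equilibrium flow is a continuous and causal function of the Brownian rough path.
\end{thm}

\subsection{Main ideas}

The forward and backward equations of the game are coupled through the optimal drift, a random vector field $v_t$. Removing a drift by a change of measure is a familiar device for forward--backward SDEs \cite{WZ18}. It appears in \cite{Mar21} for McKean--Vlasov equations and in \cite{DV21} for linear-quadratic games. Applying it only to the relevant modes goes back to the ergodic theory of SPDEs \cite{EMS01}. Three further ingredients are needed here.

\smallskip
$\bullet$ \emph{Removing the drift with a delay.}
At time $t$, a shift of a scalar noise can only produce multiples of $f_t$, so it cannot cancel $v_t$. But if $f$ oscillates, a shift during a short time cell can reproduce the integral of $v$ over the \emph{previous} cell. The remaining drift is not small, but its primitive in time is. Under the new measure the population therefore hardly depends on $v$. The price is a term in the backward equation that is the product of the martingale integrand and the delayed shift. We control it by a BMO estimate.

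\smallskip
$\bullet$ \emph{A value function smoother than the noise.}
The shift has finite energy only if $v_t\in H^s$. However, $F_t$ in \eqref{eq:fstar} does not belong to $H^s$ in general, and the norm of $(e_1,\dots,e_\ell)$ in $H^s$ is $\sqrt\ell$. Estimates for backward SPDEs that use the regularity of the coefficients at each time, as in \cite{Pen92,LTY26}, thus lose derivatives. We measure the forcing by its effect on the heat equation. Since different modes of the noise oscillate at separated frequencies, a Bessel inequality in time removes the loss (Proposition~\ref{prop:mult}).

\smallskip
$\bullet$ \emph{Returning to the original noise.}
The resulting contraction only gives an equilibrium adapted to the shifted Brownian motion. It also shows that the initial value function is Lipschitz in the initial law, and this function does not depend on the measure under which it is computed. Every equilibrium therefore solves one and the same Lipschitz McKean--Vlasov equation driven by $W$.

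\subsection{Structure of the paper}

Section~\ref{sec:prelim} contains the assumptions and the notion of equilibrium. In Section~\ref{sec:tools} we solve the control problem of a single player, with bounds that are uniform over our noises. Section~\ref{sec:main} proves a general criterion for well-posedness and deduces Theorems~\ref{thm:one} and~\ref{thm:modes} from it. Section~\ref{sec:rough} treats the dependence on the rough path.

\section{Preliminaries}\label{sec:prelim}

\subsection{Frequently used notation}

Functions on $\T^d$ are identified with periodic functions on $\R^d$, and state processes take values in $\R^d$. We denote by $\dW$ the $2$-Wasserstein distance on $\cP$. With $\jb k^2=1+|k|^2$, the norm of $H^r$ is given by $\|w\|_r^2=\sum_{k\in\mathbb Z^d}\jb k^{2r}|\hat w_k|^2$. The space $H^s$ is an algebra and embeds in $C^2$. We use Moser's inequality \cite[Chapter 13, \S3]{Tay11}: if $K_\rho=\T^d\times\{|p|\le\rho\}$, $\Phi\in C^s(K_\rho)$, $w\in H^s$ and $|w|\le\rho$, then
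\begin{equation}\label{eq:moser}
\|\Phi(\cdot,w)\|_s\le C_{d,s,\rho}\|\Phi\|_{C^s(K_\rho)}(1+\|w\|_s).
\end{equation}
The symbol $\lesssim$ hides constants depending only on $d$ and $s$. For $\ell=\infty$, the space $\R^\ell$ consists of the square-summable sequences and $W$ is cylindrical.

Each $e_j$ is a coordinate vector multiplied by $1$, by $\sqrt2\jb{k_j}^{-s}\cos(k_j\cdot x)$ or by $\sqrt2\jb{k_j}^{-s}\sin(k_j\cdot x)$, where $k_j=0$ in the first case and $|k_j|$ is nondecreasing. The map $j\mapsto k_j$ is at most $2d$-to-one, and
\[
\jb{k_j}\lesssim j^{1/d},\qquad \sum_j\jb{k_j}^{-s}<\infty,\qquad\sum_j\|e_j\|_{C^{s-d-1}}<\infty .
\]
All our noise coefficients have the form
\begin{equation}\label{eq:noise}
f_t(x)=\epsilon\sum_{j\ge1}e_j(x)\otimes\chi_j(t),\qquad \chi_j\in C([0,\infty);\R^\ell),\quad|\chi_j|\le\sqrt2,\quad 0<\epsilon\le1.
\end{equation}
Their contribution to the backward equation is the operator
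\begin{equation}\label{eq:R}
\cR(w,z)=\frac{\epsilon^2}2\sum_{j,j'}(\chi_j\cdot\chi_{j'})\,e_j^\top D^2w\,e_{j'}+\epsilon\sum_je_j\cdot D(\chi_j\cdot z),
\end{equation}
that is, $\frac12\operatorname{Tr}(ff^\top D^2w)+\operatorname{Tr}(f^\top Dz)$, for scalar $w$ and $\R^\ell$-valued $z$.

\subsection{Games and their equilibria}

\begin{assumptions}\label{assu}
The action space $A$ is Polish and $b,h,g$ are Borel functions.
\begin{enumerate}[label=(A\arabic*),ref=(A\arabic*)]
\item\label{A1} For some $L\in\mathbb N$, we have $T\le L$, and $b,h,g$ are $L$-Lipschitz in $x$, uniformly in the other variables.
\item\label{A2} The infimum $\cH(x,m,p)=\inf_{a\in A}\{b(x,m,a)\cdot p+h(x,m,a)\}$ is attained by a Borel function $\hat a(x,m,p)$.
\item\label{A3} The maps $m\mapsto g(\cdot,m)\in H^{s+1}$ and, for every $\rho>0$, $m\mapsto\cH(\cdot,m,\cdot)\in C^{s+2}(K_\rho)$ are Lipschitz on $(\cP,\dW)$.
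\end{enumerate}
\end{assumptions}

From now on $\rho=L(L+1)e^{L(L+1)}$. The game is \emph{of type $(L,L')$}, where $L'\in\mathbb N$, if for this $\rho$ the norms and the Lipschitz constants in \ref{A3} are at most $L'$. Since $\cP$ is compact, every game has a type. We write $\beta=\partial_p\cH$. If $a$ attains the infimum at $p$, the nonnegative function $q\mapsto b(x,m,a)\cdot q+h(x,m,a)-\cH(x,m,q)$ vanishes at $p$, and hence
\begin{equation}\label{eq:beta}
b(x,m,a)=\beta(x,m,p).
\end{equation}

We use the product formulation of \cite[Chapter 2]{CD18}. A \emph{set-up} consists of two filtered probability spaces satisfying the usual conditions. The common space $(\Omega^0,(\cF_t),\PP)$ carries the $(\cF_t)$-Brownian motion $W$. The private space $\Omega^1$ carries $B$ and a bounded initial state with law $m_0$ modulo $2\pi$. Neither filtration needs to be Brownian. We write $\E_t=\E[\,\cdot\,|\cF_t]$ and let $(\cG_t)$ be the completed product filtration. For a random variable $Y$ on the product, $\cL^1(Y)$ is the law on $\T^d$ of $Y(\omega^0,\cdot)$.

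An \emph{environment} is a continuous $(\cF_t)$-adapted process $m$ with values in $\cP$. If $X$ is continuous and $(\cG_t)$-adapted, then $\cL^1(X_t)$ has a version that is an environment. A control is \emph{admissible} if it is $(\cG_t)$-progressive and $\E\int_0^T\sup_x(|b|+|h|)(x,m_t,a_t)\,\ud t<\infty$.

\begin{defn}\label{def:wp}
An \emph{equilibrium} on a set-up is a pair $(m,X)$ such that $X$ is the state \eqref{eq:state} of an admissible control minimizing \eqref{eq:cost} in the environment $m$, and $m_t=\cL^1(X_t)$ for all $t$.

The game is \emph{well posed} if there is a bounded Borel map $U:[0,T]\times\cP\to H^{s+1}$, Lipschitz in the measure uniformly in time, for which the following holds. For every $m_0$ and every set-up there is exactly one equilibrium. Its value function is $U(t,\cdot,m_t)$, its flow $m$ is adapted to the augmented filtration of $W$, and
\begin{equation}\label{eq:MKV}
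\ud X_t=\beta\big(X_t,m_t,D_xU(t,X_t,m_t)\big)\ud t+\sqrt2\,\ud B_t+f_t(X_t)\,\ud W_t,\qquad m_t=\cL^1(X_t).
\end{equation}
\end{defn}

\section{The main tool box}\label{sec:tools}

\subsection{Multiplication by oscillating vector fields}

Let $J=[t_1,t_2]\subset[0,\infty)$ have length at most one. For $\varphi\in L^1(J;\mathbb C)$ and $k\in\mathbb Z^d$, put $\mu=\jb k^2$ and
\begin{equation}\label{eq:psi}
\psi(t)=\int_{t_1}^te^{-\mu(t-r)}\varphi(r)\,\ud r,\qquad[\varphi]_k^2=\mu\sup_J|\psi|^2+\mu^2\int_J|\psi|^2\,\ud t.
\end{equation}
For a function $\phi$ on $J\times\T^d$ we define $\|\phi\|_*^2=\sum_k\jb k^{2s}[\hat\phi_k]_k^2$. Young's inequality gives $[\varphi]_k^2\le2\|\varphi\|_{L^2}^2$ and $[\varphi]_k^2\le2\mu\|\varphi\|^2_{L^1}$. With Minkowski's inequality, it follows that
\begin{equation}\label{eq:star}
\|\phi\|_*^2\le2\int_J\|\phi_t\|_s^2\,\ud t,\qquad\|\phi\|_*^2\le2\Big(\int_J\|\phi_t\|_{s+1}\,\ud t\Big)^2.
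\end{equation}

\begin{lemma}\label{lem:bessel}
There is $c_*=c_*(d)$ such that
\begin{equation}\label{eq:bessel}
\sum_j[\chi_j\cdot\varphi]^2_{n_j}\le c_*\int_J|\varphi|^2\,\ud t
\end{equation}
for all $J$, all $\varphi\in L^2(J;\mathbb C^\ell)$ and all $n_j\in\mathbb Z^d$ with $|n_j|\le3|k_j|$, in each of the following cases:
\begin{enumerate}[label=(\roman*)]
\item $\chi_j$ is the $j$-th unit vector of $\R^\ell$ for $j\le\ell$, and $\chi_j=0$ for $j>\ell$;
\item $\ell=1$ and $\chi_j(t)=\sqrt2\,\mathbf 1_{j\le N}\sum_nc_n\cos(2\pi2^jR_nt)$, where $N\le\infty$, $R_n\ge1$ and $\sum_n|c_n|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Case (i) follows from $[\varphi]_k^2\le2\|\varphi\|_{L^2}^2$.

For (ii), extend $\varphi$ by zero and denote its Fourier transform in time by $\check\varphi$. The transform of $\psi$ is $\check\varphi(\zeta)/(\mu+i\zeta)$. We estimate $\int|\psi|^2$ by Plancherel's identity. We estimate $\sup|\psi|$ by Fourier inversion and Cauchy--Schwarz, using $\int_\R|\mu+i\zeta|^{-3/2}\ud\zeta\lesssim\mu^{-1/2}$. This gives
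\[
[\varphi]_k^2\lesssim\int_\R\Big(\frac{\mu}{|\mu+i\zeta|}\Big)^{1/2}|\check\varphi(\zeta)|^2\,\ud\zeta\le\int_\R\min\{1,\jb k|\zeta|^{-1/2}\}\,|\check\varphi(\zeta)|^2\,\ud\zeta .
\]
The left side of \eqref{eq:bessel} is the square of a seminorm of the family $(\chi_j)$. It therefore suffices to consider $\chi_j(t)=e^{\pm i\omega_jt}$, with a fixed sign, $\omega_j=2\pi2^jR$ and $R\ge1$. Then
\[
\sum_j[\chi_j\varphi]_{n_j}^2\lesssim\int_\R|\check\varphi(\zeta)|^2\sum_j\min\{1,3\jb{k_j}|\zeta\pm\omega_j|^{-1/2}\}\,\ud\zeta .
\]
For given $\zeta$, the inequality $|\zeta\pm\omega_j|<\omega_j/2$ forces $\frac23|\zeta|<\omega_j<2|\zeta|$, which holds for at most two indices. Each other term is $\lesssim j^{1/d}2^{-j/2}$. The inner sum is thus bounded uniformly in $\zeta$ and $R$.
\end{proof}

We call the noise \eqref{eq:noise} \emph{separated} if \eqref{eq:bessel} holds with this constant $c_*$.

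\begin{prop}\label{prop:mult}
For a separated noise and all $w\in L^2(J;H^{s+2})$, $z\in L^2(J;H^{s+1})$,
\[
\|\cR(w,z)\|_*^2\lesssim\epsilon^2\int_J\big(\|w_t\|_{s+2}^2+\|z_t\|^2_{s+1}\big)\ud t .
\]
\end{prop}

\begin{proof}
Consider the double sum in \eqref{eq:R}. Fix an entry $G$ of $D^2w$ and expand $e_j$, $e_{j'}$ and $G$ in complex exponentials. For each of the four choices of signs, we have to estimate the sum over $j,j'\ge1$ and $l\in\mathbb Z^d$ of
\[
c_{jj'}\jb{k_j}^{-s}\jb{k_{j'}}^{-s}(\chi_j\cdot\chi_{j'})(t)\,\hat G_l(t)\,e^{in\cdot x},\qquad n=\pm k_j\pm k_{j'}+l,\quad|c_{jj'}|\le1 .
\]
This series converges absolutely in $L^2(J;C(\T^d))$, because $\sum_l\|\hat G_l\|_{L^2(J)}\lesssim\|G\|_{L^2(J;H^s)}$. We split it into three parts according to which of $|l|,|k_j|,|k_{j'}|$ is the largest, breaking ties in this order.

Suppose that $|l|$ is the largest, so that $\jb n\le3\jb l$. For fixed $j,j'$, the first bound in \eqref{eq:star} shows that the sum over $l$ has norm $\lesssim\jb{k_j}^{-s}\jb{k_{j'}}^{-s}\|G\|_{L^2(J;H^s)}$. This is summable in $j$ and $j'$.

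Suppose that $|k_j|$ is the largest, and fix $j'$ and $l$. Then $n=n_j$ satisfies $|n_j|\le3|k_j|$ and takes each value at most $2d$ times. By \eqref{eq:bessel}, the squared norm of the sum over $j$ is at most
\[
2d\,3^{2s}\jb{k_{j'}}^{-2s}\sum_j\big[\chi_j\cdot(\chi_{j'}\hat G_l)\big]_{n_j}^2\lesssim\jb{k_{j'}}^{-2s}\|\hat G_l\|^2_{L^2(J)} .
\]
Summing the square roots over $j'$ and $l$ gives a bound $\lesssim\|G\|_{L^2(J;H^s)}$. The third part is symmetric to the second.

The single sum in \eqref{eq:R} is treated by the same two estimates, with the index $j'$ omitted and with the $\R^\ell$-valued function $G=\partial_iz$.
\end{proof}

\subsection{Linear backward SPDEs}

On the common space, consider
\begin{equation}\label{eq:lin}
-\ud u=\big(\Delta u+\cR(u,Z)+\phi\big)\ud t-Z\cdot\ud W-\ud M\quad\text{on }J.
\end{equation}
For an interval $J$ of any length we put
\[
\cN_J(u,Z)=\sup_J\|u\|_{s+1}^2+\int_J\big(\|u\|^2_{s+2}+\|Z\|_{s+1}^2\big)\ud t .
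\]
A \emph{solution} is a pair $(u,Z)$, with $u$ adapted and c\`adl\`ag in $H^{s+1}$, $Z$ progressive and $\E\cN_J(u,Z)<\infty$, such that every Fourier coefficient of the process $M$ defined by \eqref{eq:lin} is a local martingale whose covariation with $W$ vanishes. For the forcing terms below, the equation shows that these are square-integrable martingales. If the filtration is generated by $W$, then $\ud M=0$.

\begin{prop}\label{prop:lin}
There are $\epsilon_0\in(0,1]$ and $C_1\ge1$, depending only on $d,s$, such that the following holds for every separated noise with $\epsilon\le\epsilon_0$. First, $\sup_t\|f_t\|_{C^2}\le1$. Second, given $u_{t_2}\in L^2(\cF_{t_2};H^{s+1})$ and progressive $\phi^1,\phi^2$ for which the right side below is integrable, \eqref{eq:lin} with $\phi=\phi^1+\phi^2$ has a unique solution, and
\begin{equation}\label{eq:linest}
\E_{t_1}\cN_J(u,Z)\le C_1\E_{t_1}\bigg[\|u_{t_2}\|^2_{s+1}+\int_J\|\phi^1\|_s^2\,\ud t+\Big(\int_J\|\phi^2\|_{s+1}\,\ud t\Big)^2\bigg].
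\end{equation}
\end{prop}

\begin{proof}
We first omit $\cR$. Fix $k$ and let $\mu=\jb k^2$, $\varphi=\hat\phi_k$. The coefficient $y=\hat u_k$ must solve $-\ud y=(\varphi-|k|^2y)\ud t-\ud N$ with a square-integrable martingale $N$. This scalar linear BSDE has a unique solution, and the Kunita--Watanabe decomposition of $N$ determines $\hat Z_k$ and $\hat M_k$.

The process $\psi$ of \eqref{eq:psi} is adapted, and $w=y+\psi$ solves
\[
-\ud w=(q-|k|^2w)\ud t-\ud N,\qquad q=(|k|^2+\mu)\psi,\quad|q|\le2\mu|\psi|.
\]
Since $|J|\le1$, we obtain
\[
|w_t|\le e\,\E_t\Big[e^{-\mu(t_2-t)}|w_{t_2}|+\int_t^{t_2}e^{-\mu(r-t)}|q_r|\,\ud r\Big].
\]
The inequalities of Doob and Young bound $\E[\sup_J|w|^2+\mu\int_J|w|^2]$ by a constant times $\E[|w_{t_2}|^2+\mu^{-1}\int_J|q|^2]$. It\^o's formula for $|w|^2$ gives $\E\int_J|\hat Z_k|^2\le\E[|w_{t_2}|^2+2\int_J|w||q|]$. Consequently
\[
\E\Big[\sup_J|y|^2+\int_J\big(\mu|y|^2+|\hat Z_k|^2\big)\ud t\Big]\le C_0\,\E\big[|y_{t_2}|^2+\mu^{-1}[\varphi]_k^2\big]
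\]
with an absolute constant $C_0\ge1$. We multiply by $\mu^{s+1}$ and sum over $k$. The Fourier series of $u$ converges in $H^{s+1}$ uniformly in time, and
\[
\E\cN_J(u,Z)\le C_0\,\E\big[\|u_{t_2}\|_{s+1}^2+\|\phi\|_*^2\big].
\]

By Proposition~\ref{prop:mult} we can choose $\epsilon_0$ so that $\|\cR(w,z)\|_*^2\le(4C_0)^{-1}\cN_J(w,z)$, and also $\sqrt2\,\epsilon_0\sum_j\|e_j\|_{C^2}\le1$. Treating $\cR$ as a forcing term then defines a contraction for the norm $(\E\cN_J)^{1/2}$. By \eqref{eq:star}, its fixed point satisfies the unconditional form of \eqref{eq:linest} with $C_1=16C_0$. The conditional form follows on multiplying the data by indicators of events in $\cF_{t_1}$.
\end{proof}

In the rest of the paper, the noise is separated and $\epsilon\le\epsilon_0$ unless otherwise stated.

\subsection{The control problem of one player}

In an environment $m$, the value function is governed by the stochastic HJB equation \cite{Pen92}
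\begin{equation}\label{eq:HJB}
-\ud u=\big(\Delta u+\cR(u,Z)+\cH(\cdot,m_t,Du)\big)\ud t-Z\cdot\ud W-\ud M,\qquad u_T=g(\cdot,m_T).
\end{equation}

\begin{prop}\label{prop:HJB}
There is $\Lambda=\Lambda(d,s,L,L')$ with the following property. For a game of type $(L,L')$, any set-up and any environment on $[t_0,T]$, equation \eqref{eq:HJB} has a unique solution for which $\|u\|_{s+1}$ is bounded. It satisfies
\begin{equation}\label{eq:apriori}
|Du_t|\le\rho,\qquad\|u_t\|_{s+1}+\|\beta(\cdot,m_t,Du_t)\|_s\le\Lambda,\qquad\E_t\int_t^T\big(\|u\|^2_{s+2}+\|Z\|^2_{s+1}\big)\ud r\le\Lambda .
\end{equation}
Moreover, $u$ is the value function, optimal controls exist, and the state of every optimal control is the unique solution of
\begin{equation}\label{eq:closed}
\ud X_t=\beta(X_t,m_t,Du_t(X_t))\,\ud t+\sqrt2\,\ud B_t+f_t(X_t)\,\ud W_t .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: Truncation.} Fix $\Lambda_1>0$ and put $\lambda(w)=\min\{1,\Lambda_1/\|w\|_{s+1}\}$. By \eqref{eq:moser} and the algebra property, $w\mapsto\cH(\cdot,m,\lambda(w)Dw)$ is bounded and Lipschitz from $H^{s+1}$ to $H^s$, uniformly in $m$. Proposition~\ref{prop:lin} and Picard iteration on short intervals give a unique solution of \eqref{eq:HJB} with this truncated nonlinearity. By \eqref{eq:linest}, $\|u\|_{s+1}$ is bounded. Write $\lambda_r=\lambda(u_r)$, and note that this number does not depend on $x$.

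\emph{Step 2: Verification.} Let $a$ be admissible, and let $X$ solve \eqref{eq:state} on $[t,T]$ with $b$ replaced by $\lambda_rb$. With $p_r=\lambda_rDu_r(X_r)$, we claim that
\begin{multline}\label{eq:verif}
\E\Big[\int_t^Th(X_r,m_r,a_r)\,\ud r+g(X_T,m_T)\,\Big|\,\cG_t\Big]-u_t(X_t)\\
=\E\Big[\int_t^T\big(b(X_r,m_r,a_r)\cdot p_r+h(X_r,m_r,a_r)-\cH(X_r,m_r,p_r)\big)\ud r\,\Big|\,\cG_t\Big].
\end{multline}
Indeed, apply the product rule to $\hat u_k(r)e^{ik\cdot X_r}$. The martingale $\hat M_k$ has no covariation with $W$, nor with $B$ by independence. Take conditional expectations and form Fej\'er means in $k$. The functions $D^2u$, $DZ$ and the drift of $u$ are continuous in $x$ with integrable supremum norms, and $Du$ is bounded. Dominated convergence gives \eqref{eq:verif}.

The integrand on the right is nonnegative. It vanishes for the feedback $a_r=\hat a(X_r,m_r,p_r)$. By \eqref{eq:beta}, the corresponding closed-loop equation has Lipschitz coefficients. This feedback is admissible, because $b=\beta$ and $h=\cH-p\cdot\beta$ are bounded along it.

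\emph{Step 3: Bounds independent of $\Lambda_1$.} Take the optimal control for the initial point $(t,x)$, and use the same control process from $(t,x')$. By \ref{A1} and $\|f_r\|_{C^2}\le1$, the two states satisfy $\E[|X_r-X'_r|^2|\cG_t]\le e^{(2L+1)T}|x-x'|^2$. Thus \eqref{eq:verif} gives $u_t(x')-u_t(x)\le\rho|x-x'|$, that is, $|Du|\le\rho$.

Now \eqref{eq:moser} yields $\|\cH(\cdot,m_r,\lambda_rDu_r)\|_s\le C(1+\|u_r\|_{s+1})$ with $C=C(d,s,L,L')$. On intervals $J=[t_1,t_2]$ that are short enough in terms of $C$ and $C_1$, \eqref{eq:linest} therefore gives
\[
\E_{t_1}\cN_J(u,Z)\le2C_1\E_{t_1}\|u_{t_2}\|^2_{s+1}+1 .
\]
Iterating from $T$ and applying \eqref{eq:moser} to $\beta$ proves \eqref{eq:apriori}, with $\Lambda$ independent of $\Lambda_1$. For $\Lambda_1\ge\Lambda$ the truncation is inactive, which proves existence. Every bounded solution solves the truncated equation for large $\Lambda_1$, which proves uniqueness. The remaining assertions follow from \eqref{eq:verif} with $\lambda=1$ and from \eqref{eq:beta}.
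\end{proof}

For functions $w,w'$ with $H^{s+1}$-norms at most $\Lambda$ and gradients bounded by $\rho$, we shall also use
\begin{equation}\label{eq:lip}
\|\Phi(\cdot,m,Dw)-\Phi(\cdot,m',Dw')\|_s\le C\big(\|w-w'\|_{s+1}+\dW(m,m')\big),\qquad\Phi\in\{\cH,\beta\},
\end{equation}
with $C=C(d,s,L,L')$. This follows by applying \eqref{eq:moser} to $\partial_p\Phi(\cdot,m,\cdot)$ and to $\Phi(\cdot,m,\cdot)-\Phi(\cdot,m',\cdot)$.

\section{The restoration of uniqueness}\label{sec:main}

\subsection{General setting}

\begin{defn}\label{def:exc}
The noise is \emph{$(\kappa,\gamma)$-exciting} if there is $\delta\in(0,\gamma]$ with the following property. For each cell $I_n=[n\delta,(n+1)\delta)$, $n\ge0$, there is a linear map $\Theta_n:H^s(\T^d;\R^d)\to L^2(I_n;\R^\ell)$ such that, for all $w$,
\begin{equation}\label{eq:exc}
\frac1\delta\int_{I_n}|\Theta_nw|^2\,\ud t\le\kappa^2\|w\|_s^2,\qquad\Big\|\frac1\delta\int_{I_n}f_t\,(\Theta_nw)(t)\,\ud t-w\Big\|_{C^2}\le\gamma\|w\|_s .
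\end{equation}
\end{defn}

\begin{thm}[Criterion for well-posedness]\label{thm:crit}
For all $L,L'\in\mathbb N$ and $\kappa>0$ there is $\gamma_0=\gamma_0(L,L',\kappa)\in(0,1]$, depending also on $d$ and $s$, with the following property. If a separated noise with $\epsilon\le\epsilon_0$ is $(\kappa,\gamma_0)$-exciting, then every game of type $(L,L')$ is well posed under it.
\end{thm}

Until this theorem is proved, we fix a game of type $(L,L')$ and a $(\kappa,\gamma)$-exciting noise with $\gamma\le1$. The letter $K$ denotes constants that depend only on $d,s,L,L',\kappa$. In particular they do not depend on $\gamma$, $\delta$ or $\ell$.

We say that $(X,m,u)$ solves the \emph{equilibrium system} on $[t_0,T]$ if $m_t=\cL^1(X_t)$, $u$ is the bounded solution of \eqref{eq:HJB}, and $X$ solves \eqref{eq:closed} with $X_{t_0}\in L^2$. By Proposition~\ref{prop:HJB}, the equilibria are exactly the solutions on $[0,T]$ that have the prescribed initial state.

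\subsection{The best response under a change of measure}\label{sec:tilt}

Fix $t_0<T$, a set-up whose common probability and Brownian motion are now called $\Q$ and $\oW$, and an initial state $\xi\in L^2(\cG_{t_0};\R^d)$. Expectations in this subsection and the next are taken under $\Q$, or under its product with the private probability. Let $\cV$ be the set of $(\cF_t)$-adapted c\`adl\`ag processes $v$ on $[t_0,T]$ with values in the closed ball of radius $\Lambda$ in $H^s(\T^d;\R^d)$. We extend them by zero to $[0,t_0)$.

For $v\in\cV$, define the \emph{delayed shift}
\begin{equation}\label{eq:theta}
\theta=0\ \text{ on }I_0,\qquad\theta=\Theta_n\bar v_{n-1}\ \text{ on }I_n\ (n\ge1),\qquad\text{where }\ \bar v_n=\frac1\delta\int_{I_n}v_t\,\ud t .
\end{equation}
It is progressive, linear in $v$ and zero before $t_0$, and $\int_0^T|\theta|^2\ud t\le\kappa^2\Lambda^2(T+1)$. By Girsanov's theorem, $W^v=\oW-\int_0^\cdot\theta\,\ud t$ is a Brownian motion under the probability
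\[
\PP^v=\exp\Big(\int_0^T\theta\cdot\ud\oW-\frac12\int_0^T|\theta|^2\ud t\Big)\,\Q .
\]
Let $X$ solve
\begin{equation}\label{eq:Xv}
\ud X_t=(v_t-f_t\theta_t)(X_t)\,\ud t+\sqrt2\,\ud B_t+f_t(X_t)\,\ud\oW_t,\qquad X_{t_0}=\xi,
\end{equation}
and put $m_t=\cL^1(X_t)$. The change of measure concerns only $\Omega^0$, so it does not affect $\cL^1$. Let $(u,Z)$ be the solution of \eqref{eq:HJB} in this environment under $(\PP^v,W^v)$, and define
\[
\Gamma_\xi(v)_t=\beta(\cdot,m_t,Du_t).
\]
By \eqref{eq:apriori}, $\Gamma_\xi$ maps $\cV$ into itself. Written in terms of $W^v$, equation \eqref{eq:Xv} has drift $v$. Hence \emph{if $v$ is a fixed point of $\Gamma_\xi$, then $(X,m,u)$ solves the equilibrium system under $(\PP^v,W^v)$.}

\begin{lemma}\label{lem:Q}
Under $(\Q,\oW)$, the pair $(u,Z)$ solves \eqref{eq:lin} with $\phi=\cH(\cdot,m,Du)+Z\cdot\theta$. Moreover, for all $t\in[t_0,T]$,
\begin{equation}\label{eq:BMO}
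\E_t\int_t^T\big(\|u\|_{s+2}^2+\|Z\|_{s+1}^2\big)\ud r\le K.
\end{equation}
\end{lemma}

\begin{proof}
Denote the integral in \eqref{eq:BMO} by $S_t$. The identity $S_t^2=2\int_t^TS_r\,(-\ud S_r)$ and \eqref{eq:apriori} show that the conditional second moment of $S_t$ under $\PP^v$ is at most $2\Lambda^2$. The density of $\Q$ with respect to $\PP^v$ over $[t,T]$ has conditional second moment at most $e^{\kappa^2\Lambda^2(T+1)}$. Bayes' formula and Cauchy--Schwarz give \eqref{eq:BMO}.

The processes $\hat M_k$ have no covariation with the density process, so they remain local martingales under $\Q$. Finally, $Z\cdot\ud W^v=Z\cdot\ud\oW-Z\cdot\theta\,\ud t$.
\end{proof}

\subsection{Main contraction estimate}

Take two pairs $(v,\xi)$ and $(v',\xi')$. Objects attached to the second pair carry a prime, and a tilde denotes a difference, as in $\tilde v=v-v'$.

\begin{lemma}[Forward estimate]\label{lem:forward}
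We have
\[
\mathcal D:=\E\sup_t\dW(m_t,m_t')^2\le K\Big(\E|\tilde\xi|^2+\gamma^2\,\E\sup_t\|\tilde v_t\|_s^2\Big).
\]
\end{lemma}

\begin{proof}
Let $q_t=v_t-f_t\theta_t$ be the drift in \eqref{eq:Xv}, and define $q'$ likewise. Almost surely $\int_{t_0}^T(\|q_t\|_{C^1}^2+\|q'_t\|^2_{C^1})\ud t\le K$. Consider the primitive $P_t=\int_0^t\tilde q_r\,\ud r$, which vanishes for $t\le t_0$. For $t\in I_n$,
\[
P_t=\sum_{i=1}^{n-1}\Big(\int_{I_{i-1}}\tilde v_r\,\ud r-\int_{I_i}f_r\tilde\theta_r\,\ud r\Big)+\int_{(n-1)^+\delta}^t\tilde v_r\,\ud r-\int_{n\delta}^tf_r\tilde\theta_r\,\ud r .
\]
By \eqref{eq:exc}, each bracket has $C^2$-norm at most $\gamma\delta\sup_r\|\tilde v_r\|_s$, and there are at most $T/\delta$ brackets. The last two integrals have norm at most $K\delta\sup_r\|\tilde v_r\|_s$. As $\delta\le\gamma$, we get
\[
\sup_t\|P_t\|_{C^2}\le K\gamma\sup_t\|\tilde v_t\|_s .
\]
The field $P$ is adapted and absolutely continuous in time with values in $C^2$. It\^o's formula gives
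\[
\int_{t_0}^t\tilde q_r(X'_r)\,\ud r=P_t(X'_t)-\int_{t_0}^tDP_r(X'_r)\,\ud X'_r-\frac12\int_{t_0}^tD^2P_r(X'_r):\ud\langle X'\rangle_r .
\]
By Doob's inequality, the supremum over $t$ of this expression has second moment at most $K\gamma^2\E\sup_t\|\tilde v_t\|^2_s$. Now
\[
\tilde X_t=\tilde\xi+\int_{t_0}^t\tilde q_r(X'_r)\,\ud r+\int_{t_0}^t\big(q_r(X_r)-q_r(X'_r)\big)\ud r+\int_{t_0}^t\big(f_r(X_r)-f_r(X'_r)\big)\ud\oW_r .
\]
By Cauchy--Schwarz, the square of the middle integral is at most $K\int_{t_0}^t|\tilde X_r|^2\ud r$. Gronwall's lemma yields the stated bound for $\E\sup_t|\tilde X_t|^2$, which dominates $\mathcal D$.
\end{proof}

\begin{prop}\label{prop:contr}
There is $\gamma_0\in(0,1]$, depending only on $d,s,L,L',\kappa$, such that for $\gamma\le\gamma_0$ each map $\Gamma_\xi$ has exactly one fixed point in $\cV$. The fixed points for $\xi$ and $\xi'$ satisfy
\begin{equation}\label{eq:stab}
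\E\|u_{t_0}-u'_{t_0}\|^2_{s+1}\le K\,\E|\xi-\xi'|^2 .
\end{equation}
\end{prop}

\begin{proof}
Let $\tau\in(0,1]$ be a number to be chosen, and suppose that $2\gamma\le\tau$. Until $\tau$ is fixed, the constants $K$ do not depend on it. Cover $[t_0,T]$ backwards by
\[
J_i=[T-i\tau,T-(i-1)\tau]\cap[t_0,T],\qquad1\le i\le i_*=\lceil(T-t_0)/\tau\rceil .
\]
Set
\[
x_i=\E\sup_{J_i}\|\tilde v\|_s^2,\qquad y_i=\E\cN_{J_i}(\tilde u,\tilde Z),\qquad x_{i_*+1}=0,\qquad y_0=\E\|\tilde u_T\|^2_{s+1}\le K\mathcal D .
\]
By Lemma~\ref{lem:Q} these numbers are finite, and $(\tilde u,\tilde Z)$ solves \eqref{eq:lin} under $(\Q,\oW)$ with
\[
\phi^1=\cH(\cdot,m,Du)-\cH(\cdot,m',Du'),\qquad\phi^2=\tilde Z\cdot\theta+Z'\cdot\tilde\theta .
\]

\emph{Step 1: The forcing terms.} By \eqref{eq:lip}, we have $\E\int_{J_i}\|\phi^1\|_s^2\le K\tau(y_i+\mathcal D)$. The cells meeting $J_i$ have total length at most $2\tau$. Hence $\int_{J_i}|\theta|^2\le K\tau$ and
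\[
\E\Big(\int_{J_i}\|\tilde Z\|_{s+1}|\theta|\,\ud t\Big)^2\le K\tau y_i .
\]
For the last term, let $n$ run over the cells meeting $J_i$, and put
\[
\zeta_n=\int_{I_n\cap J_i}\|Z'\|_{s+1}^2\,\ud t,\qquad\Xi_n=\max_{n'\le n}\|\bar v_{n'-1}-\bar v'_{n'-1}\|_s^2 .
\]
The maximum is over the same cells, and $\bar v_{-1}=\bar v'_{-1}=0$. We apply Cauchy--Schwarz on each cell, then \eqref{eq:exc}, and then Cauchy--Schwarz in $n$. This gives
\[
\Big(\int_{J_i}\|Z'\|_{s+1}|\tilde\theta|\,\ud t\Big)^2\le\Big(\sum_n\kappa\sqrt{\delta\,\Xi_n\zeta_n}\Big)^2\le2\tau\kappa^2\sum_n\Xi_n\zeta_n .
\]
The variables $\Xi_n$ are nondecreasing in $n$, and $\Xi_n$ is measurable at the left endpoint of $I_n\cap J_i$. Put $\Xi_n=0$ before the first of these cells. Summation by parts and \eqref{eq:BMO} give
\[
\E\sum_n\Xi_n\zeta_n=\E\sum_n(\Xi_n-\Xi_{n-1})\sum_{n'\ge n}\zeta_{n'}\le K\,\E\max_n\Xi_n\le K(x_i+x_{i+1}).
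\]
In the last step we used that the averages involved reach at most $2\delta\le\tau$ to the left of $J_i$. Inserting the three bounds into \eqref{eq:linest}, we arrive at
\begin{equation}\label{eq:rec}
y_i\le C_1y_{i-1}+K\tau\,(y_i+\mathcal D+x_i+x_{i+1}).
\end{equation}

\emph{Step 2: Choice of $\tau$ and $\gamma_0$.} Let $\varrho=2C_1\ge2$, and define
\[
\|w\|_\tau^2=\sum_{i=1}^{i_*}\varrho^{-i}\,\E\sup_{J_i}\|w\|_s^2,\qquad\mathcal Y=\sum_{i=1}^{i_*}\varrho^{-i}y_i .
\]
The set $\cV$ is complete for this norm. Multiplying \eqref{eq:rec} by $\varrho^{-i}$ and summing gives
\[
\mathcal Y\le\tfrac12(\mathcal Y+y_0)+K\tau\big(\mathcal Y+\mathcal D+(1+\varrho)\|\tilde v\|_\tau^2\big).
\]
For $\tau$ small in terms of $K$, it follows that $\mathcal Y\le K(\mathcal D+\tau\|\tilde v\|_\tau^2)$. By \eqref{eq:lip} and Lemma~\ref{lem:forward}, there is thus a constant $K_1$, independent of $\tau$ and $\gamma$, such that
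\[
\mathcal Y+\|\Gamma_\xi(v)-\Gamma_{\xi'}(v')\|_\tau^2\le K_1\E|\tilde\xi|^2+K_1\big(\tau+\gamma^2\varrho^{1+L/\tau}\big)\|\tilde v\|_\tau^2 .
\]
We fix such a small $\tau$ with $K_1\tau\le\frac14$. Then we choose $\gamma_0\le\tau/2$ with $K_1\gamma_0^2\varrho^{1+L/\tau}\le\frac14$. For $\xi=\xi'$, the inequality says that $\Gamma_\xi$ is a contraction. For two fixed points it gives $\mathcal Y\le K_1\E|\tilde\xi|^2$. This implies \eqref{eq:stab}, since $t_0\in J_{i_*}$.
\end{proof}

\subsection{Extracting the equilibrium}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Take $\gamma_0$ from Proposition~\ref{prop:contr}.

\emph{Step 1: The master field.} Let $t_0<T$ and $\nu\in\cP$. Consider the set-up whose common filtration on $[t_0,T]$ is generated by $\oW_\cdot-\oW_{t_0}$, and a private initial state with law $\nu$ modulo $2\pi$. For the fixed point, $u_{t_0}$ is deterministic. We call it $U(t_0,\nu)$, and we put $U(T,\nu)=g(\cdot,\nu)$.

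On this set-up $\ud M=0$ by martingale representation under $\Q$, and $v,m,u,Z$ are measurable functionals of $\oW_\cdot-\oW_{t_0}$. Take any other set-up, and any initial state that depends only on $\omega^1$ and has law $\nu$ modulo $2\pi$. The same functionals of its Brownian motion solve the same equations there. By uniqueness they give the fixed point, so again $u_{t_0}=U(t_0,\nu)$. Choosing two optimally coupled private initial states in \eqref{eq:stab}, we obtain
\begin{equation}\label{eq:Ulip}
\|U(t_0,\nu)-U(t_0,\nu')\|_{s+1}\le K\dW(\nu,\nu').
\end{equation}

We claim that on every set-up and for every $\xi\in L^2(\cG_{t_0})$, the fixed point satisfies
\begin{equation}\label{eq:markov}
u_{t_0}=U(t_0,\cL^1(\xi)).
\end{equation}
Suppose first that $\xi=\sum_i\mathbf 1_{E_i}(\omega^0)\xi_i(\omega^1)$ for a finite partition $(E_i)$ in $\cF_{t_0}$. Pasting the fixed points of the maps $\Gamma_{\xi_i}$ along this partition gives a fixed point of $\Gamma_\xi$, so \eqref{eq:markov} holds. Such variables are dense in $L^2(\cG_{t_0})$. The claim follows from \eqref{eq:stab} and \eqref{eq:Ulip}.

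\emph{Step 2: Every equilibrium is generated by $U$.} Let $(X,m,u)$ solve the equilibrium system on an arbitrary set-up, with common probability $\PP$ and Brownian motion $W$. Let $t_0<T$ lie in its time interval. By \eqref{eq:apriori}, the process $v_t=\beta(\cdot,m_t,Du_t)$, $t\in[t_0,T]$, belongs to $\cV$. Define $\theta$ by \eqref{eq:theta}, and put
\[
\oW=W+\int_0^\cdot\theta\,\ud t,\qquad\Q=\exp\Big(-\int_0^T\theta\cdot\ud W-\frac12\int_0^T|\theta|^2\ud t\Big)\PP .
\]
In the construction of Subsection~\ref{sec:tilt} we then have $\PP^v=\PP$ and $W^v=W$, and $X$ solves \eqref{eq:Xv} with $\xi=X_{t_0}$. Hence $v$ is the fixed point of $\Gamma_\xi$, and \eqref{eq:markov} gives
\begin{equation}\label{eq:decouple}
u_{t_0}=U(t_0,m_{t_0})\quad\text{almost surely}.
\end{equation}

In particular this applies to the solution started from $(t,\nu)$ in Step~1. For $t_n\downarrow t$ we get
\[
\|U(t_n,\nu)-U(t,\nu)\|_{s+1}\le K\dW(\nu,m_{t_n})+\|u_{t_n}-u_t\|_{s+1}\longrightarrow0 .
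\]
Thus $U$ is right-continuous in time. Together with \eqref{eq:Ulip}, this shows that it is Borel.

\emph{Step 3: Uniqueness and adaptedness.} By \eqref{eq:decouple}, every equilibrium solves \eqref{eq:MKV}. By \eqref{eq:apriori}, \eqref{eq:lip} and \eqref{eq:Ulip}, the coefficients of that equation are bounded and Lipschitz in $(x,m)$. Gronwall's lemma shows that it has at most one solution on a given set-up. Picard iteration constructs this solution as a functional of $(X_0,B,W)$, with $m$ adapted to $W$.

\emph{Step 4: Existence.} A fixed point with $t_0=0$ and initial law $m_0$ gives an equilibrium under $(\PP^v,W^v)$. By Step~3, its flow $m$ is adapted to $W^v$. The solution of \eqref{eq:HJB} in the filtration of $W^v$ has $\ud M=0$, so it is also the solution in the larger filtration. Therefore $m,u,Z$ are adapted functionals of $W^v$, and $X$ is an adapted functional of $(X_0,B,W^v)$. Evaluating these functionals on any given set-up yields a solution of the equilibrium system there.
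\end{proof}

\subsection{Construction of the noises}

The noises in Theorems~\ref{thm:one} and~\ref{thm:modes} are separated by Lemma~\ref{lem:bessel}, provided that $R_n\ge1$ and $\sum_nc_n\le1$. It remains to verify Definition~\ref{def:exc}. We write $w=\sum_jw_je_j$, so that $\|w\|_s^2=\sum_jw_j^2$. The functions $\sqrt2\cos(2\pi2^jRt)$, $j\ge1$, have mean zero and are orthonormal for the normalized measure on every interval of length $1/R$.

\begin{proof}[Proof of Theorem~\ref{thm:modes}]
Let $\gamma_0=\gamma_0(L,L',1/\epsilon)$, and choose $N_0\ge1/\gamma_0$ with $\sum_{j>N_0}\|e_j\|_{C^2}\le\gamma_0$. In case (a), take $\delta=\gamma_0$ and the constant function $\Theta_nw=\epsilon^{-1}(w_j)_{j\le\ell}$. In case (b), take $\delta=1/R$ and
\[
(\Theta_nw)(t)=\epsilon^{-1}\sqrt2\sum_{j\le N}w_j\cos(2\pi2^jRt).
\]
The first bound in \eqref{eq:exc} holds with $\kappa=1/\epsilon$. The average of $f\,\Theta_nw$ over the cell is $\sum_{j\le\ell}w_je_j$ in case (a) and $\sum_{j\le N}w_je_j$ in case (b). So the second bound holds with $\gamma_0$, and Theorem~\ref{thm:crit} applies.
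\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
The field $F$ in \eqref{eq:fstar} is periodic and continuous with values in $C^{s-d-1}$. Put $C_F=\sup_t\|F_t\|_{C^2}$. We choose the parameters recursively, starting from $c_1=\frac12$. Given $c_1,\dots,c_n$ and $R_1,\dots,R_{n-1}$, define
\[
\kappa_n=n/c_n,\qquad\gamma_n=\min_{L,L'\le n}\gamma_0(L,L',\kappa_n),\qquad f^{<n}_t=\sum_{i<n}c_iF_{R_it}.
\]
By uniform continuity there is $R_n\ge1/\gamma_n$ such that
\[
\|f_t^{<n}-f^{<n}_{t'}\|_{C^2}\le\tfrac12c_n\gamma_n\qquad\text{whenever }|t-t'|\le1/R_n .
\]
Then put $c_{n+1}=c_n\min\{\frac12,\gamma_n/(4C_F)\}$. We have $\sum_nc_n\le1$, so the series for $f^*$ converges uniformly in $C^{s-d-1}$. Its tail $f^{>n}_t=\sum_{i>n}c_iF_{R_it}$ satisfies $\|f_t^{>n}\|_{C^2}\le2c_{n+1}C_F\le\frac12c_n\gamma_n$.

Now let a game of type $(L,L')$ and $\epsilon\in(0,\epsilon_0]$ be given. Take $n\ge\max\{L,L',1/\epsilon\}$ and $\delta=1/R_n$. On each cell $I$ use the map
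\[
\Theta w=(\epsilon c_n)^{-1}\vartheta,\qquad\vartheta(t)=\sqrt2\sum_jw_j\cos(2\pi2^jR_nt).
\]
On $I$, the function $\vartheta$ has mean zero and mean square $\|w\|_s^2$, and the average of $F_{R_nt}\,\vartheta(t)$ is $w$. Hence the first bound in \eqref{eq:exc} holds with $\kappa_n$. For any $t'\in I$,
\[
\frac1\delta\int_I\epsilon f^*_t\,(\Theta w)(t)\,\ud t-w=\frac1{c_n\delta}\int_I\big(f^{<n}_t-f_{t'}^{<n}+f_t^{>n}\big)\vartheta(t)\,\ud t ,
\]
and the right side has $C^2$-norm at most $\gamma_n\|w\|_s$. The noise $\epsilon f^*$ is therefore $(\kappa_n,\gamma_n)$-exciting. Since $\gamma_n\le\gamma_0(L,L',\kappa_n)$, Theorem~\ref{thm:crit} applies.
\end{proof}

\begin{rmk}[Additive noise does not suffice]\label{rmk:additive}
Take $b=a$, $h=\frac12|a|^2$ and uniform $m_0$. Solve the control problem without common noise for the terminal cost $-\cos x_1$, and let $\bar m$ be the flow of laws of the optimal state. The zero control has cost zero and the optimal control is not zero, so $c=\int\cos x_1\,\ud\bar m_T>0$. By symmetry, $\int\sin x_1\,\ud\bar m_T=0$. Thus $\bar m$ and all its translates are equilibria for the smooth cost
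\[
g(x,m)=-c^{-1}\int\cos(x_1-y_1)\,m(\ud y).
\]
Now add any common noise whose coefficient does not depend on $x$. The substitution $X_t\mapsto X_t-\int_0^tf_r\,\ud W_r$ removes it from the game. A continuum of equilibria therefore remains, whatever the dimension and the intensity of the noise.
\end{rmk}

\begin{rmk}[Scope of the results]
The idiosyncratic noise is needed in Proposition~\ref{prop:HJB}, and \ref{A3} excludes couplings that depend locally on the density. We have not tried to optimize $N_0$, and we obtain no more than continuity in time for $f^*$. We do not know whether one finite family of time-independent vector fields makes all smooth games well posed.
\end{rmk}

\section{Equilibria as functions of the Brownian rough path}\label{sec:rough}

Fix $\alpha\in(\frac13,\frac12)$. Let $\mathscr C_g^{0,\alpha}$ be the space of geometric $\alpha$-H\"older rough paths over $\R^\ell$ on $[0,T]$, and let $\mathbf W$ be the Stratonovich lift of $W$.

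\begin{thm}\label{thm:rough}
In case (a) of Theorem~\ref{thm:modes} with $\ell<\infty$, there is a continuous map
\[
\Psi:\cP\times\mathscr C_g^{0,\alpha}\to C([0,T];\cP)
\]
such that $\Psi(m_0,\boldsymbol\eta)_t$ depends on $\boldsymbol\eta$ only through its restriction to $[0,t]$, and the equilibrium flow on any set-up equals $\Psi(m_0,\mathbf W)$ almost surely.
\end{thm}

\begin{proof}
We apply the flow transformation of \cite{CDFO13} to \eqref{eq:MKV}. In Stratonovich form, the drift of that equation is
\[
V(t,x,\nu)=\beta\big(x,\nu,D_xU(t,x,\nu)\big)-\frac{\epsilon^2}2\sum_{j\le\ell}(De_j\,e_j)(x).
\]
It is bounded, and Lipschitz in $(x,\nu)$.

We use the following facts from \cite[Chapters 11 and 17]{FV10}. For smooth vector fields with bounded derivatives, the rough equation $\ud\varphi_t=\epsilon\sum_{j\le\ell}e_j(\varphi_t)\,\ud\boldsymbol\eta^j_t$ generates a flow of diffeomorphisms. This flow, its inverse $\pi_t=\varphi_t^{-1}$ and their derivatives depend continuously on $\boldsymbol\eta$, uniformly in $(t,x)$. For $\boldsymbol\eta=\mathbf W$ it is almost surely the Stratonovich flow.

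For a fixed $\boldsymbol\eta$, consider on the private space the equation
\begin{equation}\label{eq:Y}
\ud Y_t=\big(D\pi_t\,V(t,\cdot,\nu_t)+\Delta\pi_t\big)(\varphi_t(Y_t))\,\ud t+\sqrt2\,D\pi_t(\varphi_t(Y_t))\,\ud B_t,
\end{equation}
where $Y_0\sim m_0$ and $\nu_t$ is the law of $\varphi_t(Y_t)$ on $\T^d$. This is a classical McKean--Vlasov equation. Its coefficients are bounded and Lipschitz, locally uniformly in $\boldsymbol\eta$, and they are continuous in $\boldsymbol\eta$ for the supremum norm. By Picard iteration and Gronwall's lemma, $\Psi(m_0,\boldsymbol\eta)=\nu$ is well defined, causal and continuous.

Finally, let $(m,X)$ be the equilibrium and take $\boldsymbol\eta=\mathbf W$. By the It\^o--Wentzell formula, $Y_t=\pi_t(X_t)$ satisfies \eqref{eq:Y} with $m_t$ in place of $\nu_t$. This equation contains no integral against $W$, so it holds on the private space for almost every $\omega^0$. There $m_t$ is the law of $\varphi_t(Y_t)$. Uniqueness for \eqref{eq:Y} gives $m=\Psi(m_0,\mathbf W)$.
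\end{proof}

\begin{rmk}
The optimal drift $\beta(\cdot,m_t,D_xU(t,\cdot,m_t))$ is then a continuous and causal function of $\mathbf W$ as well. In contrast to the pathwise problem of \cite[Section 5]{FHTZ26}, the noise is frozen only after the optimization has been carried out, so the players use no information about its future.
\end{rmk}

\end{document}
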